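\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\lawto}{\stackrel{\scriptscriptstyle law}{\longrightarrow}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\boW}{\mathcal W}
\newcommand{\boN}{\mathcal N}
\newcommand{\boL}{\mathcal L}
\newcommand{\boG}{\mathcal G}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\bphi}{\bar\varphi}

\begin{document}

\title{Inducing without conditions,\\ and the limit theorems of\\ nonuniformly hyperbolic systems}
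\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Birkhoff sums of an ergodic map or flow satisfy a limit theorem, with a regularly varying normalization of positive index, if and only if those of an induced system do. We prove this with no condition on the return time, on the observable or on the maxima of the sums, which settles a problem left open by Chazottes and Gou\"ezel. We then describe the limit theorems of H\"older observables for any hyperbolic SRB or equilibrium measure of a $C^{1+\beta}$ diffeomorphism, with no assumption on the rate of mixing. Either the central limit theorem holds, or $|S_nf|/\sqrt n$ tends to infinity in probability. In particular, summable correlations imply the central limit theorem. All limit laws are stable, and every nondegenerate limit theorem for $S_nf/B_n$ has an almost-sure version. This last statement can fail when one Lyapunov exponent vanishes.
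\end{abstract}

\tableofcontents

\section{Introduction}

For sums $S_n=Z_0+\dots+Z_{n-1}$ of centered i.i.d.\ random variables, the theory of limit laws is complete. If the variance is finite, $S_n/\sqrt n$ is asymptotically Gaussian. If it is infinite, $|S_n|/\sqrt n$ tends to infinity in probability. Whatever the normalization $B_n$, a nondegenerate limit $\boW$ of $S_n/B_n$ is stable, and its existence can be read off the tails of $Z_0$ \cite{Fe}. Finally, such a limit theorem can be observed along a single realization \cite{BC}: almost surely,
\begin{equation}\label{aslt}
\frac1{\log N}\sum_{k=1}^N\frac1k\,\delta_{S_k/B_k}\lawto\boW .
\end{equation}

Suppose now that $Z_j=f\circ T^j$, where $T$ preserves an ergodic probability measure $m$, and write $S_nf$ for the sums. Outside the uniformly hyperbolic case, the theory consists mostly of sufficient conditions. Typically one finds an induced map with good hyperbolicity, estimates the tail of the return time, and deduces a limit theorem \cite{Yo1,Yo2,Go1}; see \cite{BCS} for a recent approach based on strong positive recurrence.

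Chazottes and Gou\"ezel \cite{CG} put forward the principle that a proof of a classical limit theorem should always yield \eqref{aslt} as well. They confirmed it for spectral, martingale and induction proofs. Two questions arise from their work. The first is raised in their introduction: they found that almost-sure limit theorems can be induced with no side condition, and tried to do the same for classical ones, but needed a maximal inequality. Is any condition necessary? The second concerns the principle itself: does the classical theorem imply the almost-sure one, regardless of how it was obtained?

We answer both questions. The answer to the first lets us reason backwards, from a limit theorem to the induced system, and this leads to the whole i.i.d.\ picture for nonuniformly hyperbolic systems.
\begin{itemize}
\item \textbf{Induction.} A limit theorem with a regularly varying normalization of positive index holds for a map or a flow if and only if it holds for the induced map (Theorems~\ref{thm:induce} and~\ref{thm:susp}). One has to compare a sum stopped at a deterministic time with a sum stopped at a nearby random time. The usual way is to control all the intermediate sums. We use instead that both endpoints have laws which are uniformly absolutely continuous with respect to the invariant measure. Each endpoint is then close, as measured by the Birkhoff sums, to most points of the orbit segment that follows it, and the two segments overlap.

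\item \textbf{Nonzero Lyapunov exponents.} Let $m$ be any ergodic hyperbolic SRB or equilibrium measure of a $C^{1+\beta}$ diffeomorphism, and let $f$ be H\"older with zero mean. Then either the central limit theorem holds or $|S_nf|/\sqrt n\to\infty$ in probability. All limit laws are stable, they are governed by an i.i.d.\ model, and they come with \eqref{aslt} (Theorem~\ref{thm:smooth}). In particular the central limit theorem follows from a bound on the variance alone, for instance from the summability of the correlations of the single function $f$ (Corollary~\ref{cor:GK}). The same holds on every Young tower with integrable return time (Theorem~\ref{thm:tower}).

\item \textbf{A zero exponent.} There is an ergodic affine map of $\T^3$ with a $C^\infty$ observable which satisfies the central limit theorem but not its almost-sure version (Theorem~\ref{thm:counter}).
\end{itemize}

The transfer of limit theorems from a base to a suspension goes back to Ratner \cite{Ra}. The general results of Melbourne and T\"or\"ok \cite{MT}, Gou\"ezel \cite{Go2}, Zweim\"uller \cite{Zw} and \cite[Theorem 2.12]{CG} all put conditions on the fluctuations of the return time or on the maxima of the sums. Melbourne and Varandas \cite{MV} have a converse for stable laws, again under a condition on the return time. For functional limit theorems, which we do not consider, see \cite{LMM}.

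Our results on hyperbolic systems have predecessors in other settings. For Gibbs--Markov maps, where no return time is involved, Gou\"ezel \cite{Go3} characterized all limit theorems, completing the work of Aaronson and Denker \cite{AD}. For recurrent Markov chains, the central limit theorem is characterized by the second moment of an excursion \cite{Chu,Che}. The stability of limit laws for strongly mixing sequences is due to Ibragimov \cite[Chapter 18]{IL}, and we reuse his argument. With zero exponents the statistical behavior of smooth systems is far more flexible \cite{DDKN}. Counterexamples concerning \eqref{aslt} for independent, not identically distributed variables are in \cite{BDM}.

Section~\ref{results} contains the precise statements. The later sections contain the proofs.

\section{Statement of main results}\label{results}

\subsection{Notions of convergence}

All probability spaces are standard. A \emph{normalization} is a measurable function $B:\R_+^*\to\R_+^*$ which is regularly varying with positive index: for some $H>0$, $B(ct)/B(t)\to c^H$ as $t\to\infty$, for every $c>0$. Such a function is asymptotically equivalent to an increasing one which is a renormalization function in the sense of \cite[Definition 2.1]{CG}, see \cite{BGT}. None of the notions below is affected by this replacement, and we make it freely.

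\begin{defn}
The sequence $S_nf/B_n$ satisfies an \emph{almost-sure limit theorem} towards $\boW$ if \eqref{aslt} holds, with $S_k=S_kf(x)$, for almost every $x$. It \emph{escapes} if, for every $K>0$,
\[
\sup_{A\in\R}\ m\{|S_nf-A|\le KB_n\}\to0 .
\]
\end{defn}

A random variable is \emph{nondegenerate} if it is not almost surely constant.

\subsection{Induction arguments}

\begin{thm}\label{thm:induce}
Let $T$ be an ergodic probability preserving map of $(X,m)$, and let $Y\subset X$ have positive measure. Let $\phi$ be the first return time to $Y$, and let $S_n^Y$ denote the Birkhoff sums of the induced map. Let $f:X\to\R^d$ be measurable, put $f_Y=\sum_{k<\phi}f\circ T^k$, and let $B$ be a normalization. For every random vector $\boW$,
\[
\frac{S_nf}{B(n)}\lawto\boW\ \text{ under } m
\quad\Longleftrightarrow\quad
\frac{S_n^Yf_Y}{B(n/m(Y))}\lawto\boW\ \text{ under } m(\,\cdot\,|Y).
\]
\end{thm}

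The implication from right to left is \cite[Theorem 2.12]{CG} without its hypotheses of tight maxima and integrability.

We treat maps and flows together. Let the time set $\I$ be $\N=\{0,1,\dots\}$ or $\R_+$, with counting or Lebesgue measure $\dd k$. Let $R$ be an ergodic probability preserving map of $(Y,\mu)$, with Birkhoff sums $S_n^Y$. Let $\phi:Y\to\I\setminus\{0\}$ be integrable, with mean $\bphi$, and write $\phi_n=S_n^Y\phi$. The \emph{suspension} is
\[
X=\{(y,\ell)\in Y\times\I:\ \ell<\phi(y)\},\qquad m=(\mu\otimes\dd\ell)/\bphi ,
\]
with the ergodic measure preserving maps $T_t(y,\ell)=(y,\ell+t)$, $t\in\I$, where $(y,\phi(y))$ is identified with $(Ry,0)$. For a measurable $f:X\to\R^d$ which is integrable along each fiber, put
\[
S_tf=\int_{\I\cap[0,t)}f\circ T_k\dd k,\qquad g(y)=S_{\phi(y)}f(y,0).
\]
We call $g$ the \emph{induced function}.

\begin{thm}\label{thm:susp}
Let $B$ be a normalization. Then $S_tf/B(t)\lawto\boW$ under $m$ if and only if $S_n^Yg/B(n\bphi)\lawto\boW$ under $\mu$. Moreover, $S_tf/B(t)$ is tight as $t\to\infty$ if and only if $S_n^Yg/B(n\bphi)$ is tight.
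\end{thm}

\subsection{Towers over Gibbs--Markov maps}

\begin{defn}
Let $R$ be a map of a bounded metric space $Y$ which preserves a Borel probability measure $\mu$. We call $R$ \emph{Gibbs--Markov} (with full branches) if there are $\kappa<1$ and a countable partition $\alpha$ of $Y$ into sets of positive measure such that:
\begin{enumerate}
\item $R$ maps each $a\in\alpha$ bijectively onto $Y$, and the inverse $v_a$ satisfies $\Lip(v_a)\le\kappa$.
\item The densities $J_a=\dd(\mu\circ v_a)/\dd\mu$ satisfy $\sup_a\Lip(\log J_a)<\infty$.
\end{enumerate}
A \emph{tower} is a suspension over such a map, with $\I=\N$, whose roof $\phi$ is integrable and constant on each $a\in\alpha$. We write $T=T_1$.
\end{defn}

For $g:Y\to\R$, let $Dg(a)=\Lip(g\circ v_a)$ and
\[
\norm g_*=\int|g|\dd\mu+\sum_{a\in\alpha}\mu(a)Dg(a).
\]
For a H\"older observable on a Young tower \cite{Yo2} one has $Dg(a)\le C\phi(a)$, so $\norm g_*<\infty$.

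\begin{thm}\label{thm:tower}
On a tower, let $f\in L^1(m)$ be real valued with $\int f\dd m=0$, and assume that its induced function satisfies $\norm g_*<\infty$.
\begin{enumerate}
\item[\rm(i)] If $g\in L^2(\mu)$, then $f=h+U\circ T-U$, where $U$ is measurable and the $h\circ T^n$ are square integrable reverse martingale differences. Moreover, $S_nf/\sqrt n\lawto\boN(0,\int h^2\dd m)$. If $g\notin L^2(\mu)$, then $S_nf/\sqrt n$ escapes.

\item[\rm(ii)] Suppose that $(S_nf-A_n)/B_n\lawto\boW$, where $A_n\in\R$, $B_n\to\infty$ and $\boW$ is nondegenerate. Then $\boW$ is stable of some index $p\in[1,2]$, and $t\mapsto B_{\lfloor t\rfloor}$ is regularly varying of index $1/p$. If $p>1$, then $A_n/B_n$ converges.

\item[\rm(iii)] Suppose that $g\notin L^2(\mu)$, and let $Z_1,Z_2,\dots$ be i.i.d.\ with the law of $g$. For every $B_n\to\infty$ and every nondegenerate $\boW$,
\[
\frac{S_nf}{B_n}\lawto\boW\quad\Longleftrightarrow\quad
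\frac{Z_1+\dots+Z_{\lfloor n/\bphi\rfloor}}{B_n}\lawto\boW .
\]

\item[\rm(iv)] Suppose that $S_nf/B_n\lawto\boW$ with $B_n\to\infty$, and that either $\boW$ is nondegenerate or $B_n$ is given by a normalization. Then $S_nf/B_n$ satisfies an almost-sure limit theorem towards $\boW$.
\end{enumerate}
\end{thm}

It was shown in \cite[Theorem 2.19]{CG} that a limit theorem holds when $g$ lies in the domain of attraction of a stable law of index $p>1$. Theorem~\ref{thm:tower} shows that this condition is also necessary. By (ii), the absence of centering in (iii) and (iv) is no restriction unless $p=1$. For $p=1$ with a genuine centering we claim only (ii).

\subsection{Applications}

\subsubsection{Nonuniformly hyperbolic diffeomorphisms}

Let $T$ be a $C^{1+\beta}$ diffeomorphism of a closed manifold $M$ of dimension at least two, with $\beta>0$. An ergodic invariant probability measure $m$ is \emph{hyperbolic} if none of its Lyapunov exponents is zero. We consider two classes of measures. The first consists of those which satisfy Pesin's formula, meaning that the entropy is the sum of the positive exponents. It contains the SRB measures and the invariant volumes. The second consists of the equilibrium measures of H\"older potentials on $M$, and contains the measures of maximal entropy.

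\begin{thm}\label{thm:smooth}
Let $m$ be a nonatomic ergodic hyperbolic measure in one of these two classes. Let $f:M\to\R$ be H\"older continuous with $\int f\dd m=0$.
\begin{enumerate}
\item[\rm(i)] Either $S_nf/\sqrt n\lawto\boN(0,\sigma^2)$ for some $\sigma\ge0$, or $S_nf/\sqrt n$ escapes. The first case occurs with $\sigma=0$ if and only if $f$ is a measurable coboundary.

\item[\rm(ii)] If $(S_nf-A_n)/B_n\lawto\boW$, with $B_n\to\infty$ and $\boW$ nondegenerate, then $\boW$ is stable of index $p\in[1,2]$ and $B_n$ is regularly varying of index $1/p$. If $p>1$, then $A_n/B_n$ converges.

\item[\rm(iii)] If $S_nf/\sqrt n$ escapes, there are $c\in(0,1]$ and centered i.i.d.\ variables $Z_i$ such that, for all $B_n\to\infty$ and all nondegenerate $\boW$, $S_nf/B_n\lawto\boW$ if and only if $(Z_1+\dots+Z_{\lfloor cn\rfloor})/B_n\lawto\boW$.

\item[\rm(iv)] If $S_nf/B_n\lawto\boW$ with $B_n\to\infty$, and either $\boW$ is nondegenerate or $B_n$ is given by a normalization, then $S_nf/B_n$ satisfies an almost-sure limit theorem towards $\boW$.
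\end{enumerate}
\end{thm}

\begin{cor}\label{cor:GK}
In this setting, suppose that
\[
V:=\liminf_{n\to\infty}\frac1n\int(S_nf)^2\dd m<\infty ,
\]
which is the case if $\sum_n|\int f\cdot f\circ T^n\dd m|<\infty$. Then $f$ satisfies the central limit theorem and its almost-sure version, with a variance $\sigma^2\le V$.
\end{cor}

\begin{proof}
By Chebyshev's inequality, $S_nf/\sqrt n$ does not escape. Apply (i) and (iv). The bound on $\sigma^2$ is Fatou's lemma for convergence in law.
\end{proof}

On a surface, an ergodic measure of positive entropy is hyperbolic, by Ruelle's inequality. So these results apply to every ergodic area preserving $C^{1+\beta}$ surface diffeomorphism of positive entropy.

\subsubsection{Suspension flows}

\begin{cor}
Consider a suspension semiflow over a Gibbs--Markov map, with an arbitrary positive integrable roof. Let $f$ be an observable whose induced function satisfies $\norm g_*<\infty$ and $\int g\dd\mu=0$. If $S_tf/\sqrt t$ is tight as $t\to\infty$, then it converges in law to a centered Gaussian.
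\end{cor}

\begin{proof}
By Theorem~\ref{thm:susp}, $S_n^Yg/\sqrt n$ is tight. By Theorem~\ref{thm:tower}(i) for the roof $1$, it converges to a centered Gaussian. Apply Theorem~\ref{thm:susp} again.
\end{proof}

\subsubsection{A system with a zero exponent}

\begin{thm}\label{thm:counter}
There are an affine map $T$ of $\T^3$, ergodic for Lebesgue measure, and $f\in C^\infty(\T^3)$ of zero mean such that $S_nf/\sqrt n\lawto\boN(0,1)$, while for almost every point the measures
\[
\frac1{\log N}\sum_{k=1}^N\frac1k\,\delta_{S_kf/\sqrt k}
\]
do not form a tight family.
\end{thm}

This example satisfies all the hypotheses of Theorem~\ref{thm:smooth} except hyperbolicity.

\medskip

Theorems~\ref{thm:induce} and~\ref{thm:susp} are proved in Section~\ref{sec:induce}. Section~\ref{sec:general} gives two estimates on characteristic functions, from which Theorem~\ref{thm:tower} is derived in Section~\ref{sec:tower}. Section~\ref{sec:smooth} reduces Theorem~\ref{thm:smooth} to Theorem~\ref{thm:tower}, and Section~\ref{sec:counter} constructs the example.

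\section{Inducing classical limit theorems}\label{sec:induce}

In the first three statements of this section, $(T_t)_{t\in\I}$ is any measurable semigroup preserving a probability measure $m$. We will replace maximal inequalities by the following pointwise bound. Averaging over an auxiliary time is a familiar device, used for instance in Aldous' tightness criterion \cite{Al}.

\begin{lem}\label{lem:avg}
Let $\rho:X\times\I\to\R_+$ be measurable and satisfy
\begin{equation}\label{triangle}
\rho(x,\tau)\le\rho(x,k)+\rho(T_\tau x,k-\tau)\qquad\text{whenever }\tau\le k .
\end{equation}
For an integer $L\ge1$, put $a_L(x)=L^{-1}\int_{\I\cap[0,2L)}\rho(x,k)\dd k$. Then
\[
\rho(x,\tau)\le a_L(x)+a_L(T_\tau x)\qquad\text{for all }x\text{ and all }\tau\le L .
\]
\end{lem}

\begin{proof}
Average \eqref{triangle} over $k\in\I\cap[L,2L)$. Both $k$ and $k-\tau$ stay in $[0,2L)$.
\end{proof}

Since $S_\tau f(x)=S_kf(x)-S_{k-\tau}f(T_\tau x)$, condition \eqref{triangle} holds for $\rho(x,k)=\min(1,|S_kf(x)|/b)$ with $b>0$. For real $f$ it also holds for $\rho(x,k)=|e^{iS_kf(x)}-1|$.

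A family of probability measures on $X$ is \emph{uniformly absolutely continuous} if the measures it gives to a set $E$ tend to $0$ uniformly as $m(E)\to0$. For example, if $m'\ll m$, then the images of $m'$ under maps preserving $m$ form such a family.

\begin{prop}\label{prop:random}
Let $B$ be a normalization such that $S_tf/B(t)$ is tight as $t\to\infty$. On some probability space, let $\zeta$ be a random point of $X$, and let $\sigma_t,\tau_t\in\I$ be random times indexed by $t\to\infty$. Assume that $(\sigma_t-\tau_t)/t\to0$ in probability, and that the laws of the points $T_{\sigma_t}\zeta$ and $T_{\tau_t}\zeta$ are uniformly absolutely continuous. Then
\[
\frac{S_{\sigma_t}f(\zeta)-S_{\tau_t}f(\zeta)}{B(t)}\to0\quad\text{in probability.}
\]
\end{prop}

\begin{proof}
We may assume that $B$ is increasing. Let $H$ be its index and fix $\epsilon>0$. Choose $K$ and $k_0$ such that $m\{|S_kf|>KB(k)\}\le\epsilon$ for all $k\ge k_0$. Then choose $\delta>0$ with $2(3\delta)^H\le\epsilon/K$. Put $L=\lceil\delta t\rceil$ and $\rho(x,k)=\min(1,|S_kf(x)|/B(t))$.

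If $t$ is large and $k_0\le k<2L$, then $B(k)\le B(3\delta t)\le\epsilon B(t)/K$, and therefore $\int\rho(\cdot,k)\dd m\le2\epsilon$. Hence $\int a_L\dd m\le5\epsilon$ for large $t$, and
\begin{equation}\label{badset}
m\{a_L>\sqrt\epsilon\}\le5\sqrt\epsilon .
\end{equation}
The event $|\sigma_t-\tau_t|\le L$ has probability tending to $1$. On it, Lemma~\ref{lem:avg} applied at the point $T_{\min(\sigma_t,\tau_t)}\zeta$ gives
\[
\min\left(1,\frac{|S_{\sigma_t}f(\zeta)-S_{\tau_t}f(\zeta)|}{B(t)}\right)
\le a_L(T_{\sigma_t}\zeta)+a_L(T_{\tau_t}\zeta).
\]
By \eqref{badset} and uniform absolute continuity, the probability that the right side exceeds $2\sqrt\epsilon$ is bounded, for all large $t$, by a quantity which tends to $0$ with $\epsilon$.
\end{proof}

We also need Eagleson's theorem \cite{Ea}, in a uniform form. Write
\[
\Phi_t(s)=\int e^{is\cdot S_tf}\dd m .
\]

\begin{lem}\label{lem:eagleson}
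Assume that the semigroup is ergodic. As $s\to0$,
\[
\sup_{t\in\I}\left|\int h\,e^{is\cdot S_tf}\dd m-\Phi_t(s)\int h\dd m\right|\to0 ,
\]
uniformly for $h$ in a compact subset of $L^1(m)$. In particular, if $B(t)\to\infty$ and $S_tf/B(t)\lawto\boW$ under $m$, the same holds under any probability measure $m'\ll m$.
\end{lem}

\begin{proof}
The expression inside the absolute value is linear in $h$, is bounded by $2\norm h_{L^1}$, and vanishes for constant $h$. By the mean ergodic theorem it is enough to treat $h=u\circ T_k-u$ with $u$ bounded. In that case
\[
\int h\,e^{is\cdot S_tf}\dd m=\int u\circ T_k\,\bigl(e^{is\cdot S_tf}-e^{is\cdot S_tf\circ T_k}\bigr)\dd m .
\]
As $S_tf\circ T_k-S_tf=S_kf\circ T_t-S_kf$, this is at most $2\norm u_\infty\int|e^{is\cdot S_kf}-1|\dd m$ in modulus. This bound does not depend on $t$ and tends to $0$ with $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:susp}]
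For $x=(y,\ell)$, define $N_t(x)$ by $\phi_{N_t}(y)\le\ell+t<\phi_{N_t+1}(y)$, and put $F(x)=S_\ell f(y,0)$. The base point of $T_tx$ is $R^{N_t}y$, and
\begin{equation}\label{laps}
S_tf(x)=S^Y_{N_t(x)}g(y)+F(T_tx)-F(x).
\end{equation}

\emph{From the base to the suspension.} Assume that $S_n^Yg/B(n\bphi)$ is tight. Let $x=(y,\ell)$ have law $m$, so that $y$ has law $\mu'=(\phi/\bphi)\mu$. Put $n_t=\lfloor t/\bphi\rfloor$. By Birkhoff's theorem, $(N_t-n_t)/t\to0$ almost surely. Since $T_t$ preserves $m$, the point $R^{N_t}y$ has law $\mu'$ for every $t$. The law of $R^{n_t}y$ is the image of $\mu'$ under a map preserving $\mu$.

Proposition~\ref{prop:random} therefore applies to the system $(Y,\mu,R)$, the point $y$ and the times $N_t$ and $n_t$. The law of $F\circ T_t$ does not depend on $t$, so \eqref{laps} yields
\[
\frac{S_tf(x)-S^Y_{n_t}g(y)}{B(t)}\to0\quad\text{in probability.}
\]
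Now $B(n_t\bphi)\sim B(t)$. Tightness under $\mu$ implies tightness under $\mu'$, and convergence in law passes from $\mu$ to $\mu'$ by Lemma~\ref{lem:eagleson}. This proves one direction of both assertions.

\emph{From the suspension to the base.} Assume that $S_tf/B(t)$ is tight. Let $y$ have law $\mu$, and let $u$ be independent of $y$ and uniform on $[0,1)$. Put $\ell_n=u\,\phi(R^ny)$ if $\I=\R_+$, and $\ell_n=\lfloor u\,\phi(R^ny)\rfloor$ if $\I=\N$. All the points $\zeta_n=(R^ny,\ell_n)$ have the same law $m'$, whose density with respect to $m$ is $\bphi/\phi$. For $n\ge1$ put
\[
\sigma_n=\phi_n(y)+\ell_n-\ell_0,\qquad\tau_n=\lfloor n\bphi\rfloor .
\]
Then $T_{\sigma_n}\zeta_0=\zeta_n$ and $(\sigma_n-\tau_n)/n\to0$ in probability. The law of $T_{\tau_n}\zeta_0$ is the image of $m'$ under a map preserving $m$. So Proposition~\ref{prop:random} applies to $\zeta_0$. By \eqref{laps}, $S_{\sigma_n}f(\zeta_0)=S_n^Yg(y)+F(\zeta_n)-F(\zeta_0)$, and hence
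\[
\frac{S_n^Yg(y)-S_{\tau_n}f(\zeta_0)}{B(n\bphi)}\to0\quad\text{in probability.}
\]
We conclude as before, passing from $m$ to $m'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induce}]
Form the discrete suspension of the induced map with roof $\phi$. By Kac's formula, $\bphi=1/m(Y)$, and $(y,\ell)\mapsto T^\ell y$ is a measure preserving semiconjugacy from the suspension to $(X,m,T)$. The lift of $f$ has induced function $f_Y$. Apply Theorem~\ref{thm:susp}.
\end{proof}

\section{General results on characteristic functions}\label{sec:general}

\subsection{Spectral estimates on the base}

Let $R$ be Gibbs--Markov. Let $\boG$ be the Banach algebra of bounded Lipschitz functions on $Y$, with norm $\norm u=\norm u_\infty+\Lip(u)$. Its unit ball is relatively compact in $L^1(\mu)$, since the cylinders of length $k$ have diameter at most $\kappa^k\diam Y$. The transfer operator is $\boL u=\sum_aJ_a\cdot u\circ v_a$, and $\norm{J_a}\le C\mu(a)$. It has a spectral gap \cite{AD}: for some $\varrho<1$,
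\begin{equation}\label{gap}
\norm{\boL^nu-\textstyle\int u\dd\mu}\le C\varrho^n\norm u .
\end{equation}
For a real function $g$, put $\boL_gu=\boL(e^{ig}u)$. The next lemma is a standard perturbation argument (compare \cite{AD,Go1,Go3}). We include it because we need constants that are uniform in $g$.

\begin{lem}\label{lem:spectral}
We have $\norm{\boL g}\le C\norm g_*$ and $\norm{\boL_g-\boL}_{\boG\to\boG}\le C\norm g_*$. If $\norm g_*$ is small enough, there is $\lambda(g)$ with $|\lambda(g)|\le1$ such that, for all $n$,
\begin{gather}
\left|\int e^{iS_n^Yg}\dd\mu-\lambda(g)^n\right|\le C\norm g_*+C\varrho_1^n,\label{powers}\\
\left|\lambda(g)-\int e^{ig}\dd\mu\right|\le C\norm g_*^2 .\label{eigen}
\end{gather}
The constants $C$ and $\varrho_1<1$ do not depend on $g$.
\end{lem}

\begin{proof}
Both $\norm{g\circ v_a}$ and $\norm{e^{ig\circ v_a}-1}$ are at most $\mu(a)^{-1}\int_a|g|\dd\mu+CDg(a)$. Multiplying by $\norm{J_a}$ and summing over $a$ gives the first two bounds.

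By \eqref{gap} and perturbation theory, if $\norm g_*$ is small, then $\boL_g$ has a simple leading eigenvalue $\lambda(g)$, and $\boL_g^n=\lambda(g)^n\Pi_g+O(\varrho_1^n)$, where the projector satisfies $\norm{\Pi_g-\Pi_0}\le C\norm g_*$. The eigenfunction $w$ with $\int w\dd\mu=1$ then satisfies $\norm{w-1}\le C\norm g_*$. Since $\boL_g$ is a contraction of $L^1(\mu)$, we have $|\lambda(g)|\le1$. The identity $\int e^{iS_n^Yg}\dd\mu=\int\boL_g^n1\dd\mu$ gives \eqref{powers}. Finally,
\[
\lambda(g)=\int e^{ig}w\dd\mu=\int e^{ig}\dd\mu+\int(e^{ig}-1)(w-1)\dd\mu ,
\]
which gives \eqref{eigen}.
\end{proof}

\subsection{Approximate multiplicativity on the tower}

From now until the end of Section~\ref{sec:tower}, the hypotheses of Theorem~\ref{thm:tower} are in force. Recall that $\Phi_n(s)=\int e^{isS_nf}\dd m$. The tower is not assumed to be mixing.

\begin{lem}\label{lem:mult}
As $s\to0$, we have $\sup_{n,k\ge0}|\Phi_{n+k}(s)-\Phi_n(s)\Phi_k(s)|\to0$.
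\end{lem}

\begin{proof}
We may assume that $n\ge1$. For two families of random variables indexed by $(n,k)$, write $\approx$ if the family of their differences is tight. Replacing one by the other changes a characteristic function by an amount which tends to $0$ with $s$, uniformly in $n$ and $k$.

Let $e(x)\ge0$ be the first entrance time of $x$ into $Y\times\{0\}$. Put $E(x)=S_{e(x)}f(x)$ and $\sigma_n=n+e\circ T^n$. Then
\[
G_n:=S_{\sigma_n}f-E=S_nf+E\circ T^n-E\approx S_nf .
\]
With $z=T^nx$, we have $S_kf(T^{\sigma_n}x)-S_kf(z)=S_{e(z)}f(T^kz)-S_{e(z)}f(z)$. When $e(z)\le K$, this is bounded in modulus by $S_K|f|(T^kz)+S_K|f|(z)$. Hence $S_kf\circ T^{\sigma_n}\approx S_kf\circ T^n$.

For $x=(y,\ell)$, let $j\ge1$ be the least integer with $\phi_j(y)\ge\ell+n$. Then $T^{\sigma_n}x=(R^jy,0)$. Let $a_i\in\alpha$ be the element containing $R^iy$. Since $\phi$ is constant on the elements of $\alpha$, the data $(\ell;a_0,\dots,a_{j-1})$ define a countable partition of $X$, and each atom $Q$ is the product of a cylinder of length $j$ and a level. The map $T^{\sigma_n}$ sends $m(\,\cdot\,|Q)$ to a probability measure $h_Q\,\mu$ on $Y\times\{0\}$, and
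\[
\Lip(\log h_Q)\le(1-\kappa)^{-1}\sup_a\Lip(\log J_a).
\]
So the densities of these measures with respect to $m$ lie in a fixed compact subset of $L^1(m)$.

The function $G_n$ is the sum of the $g(R^iy)$ over $0\le i<j$, with the term $i=0$ omitted if $\ell>0$. Its oscillation on $Q$ is at most
\[
\diam(Y)\sum_{i<j}\kappa^{j-1-i}Dg(a_i).
\]
Pass to the natural extension of $R$, and let $a(y)$ be the element of $\alpha$ associated with $y$. The last sum is at most $V(R^{j-1}y)$, where $V(y)=\sum_{i\ge0}\kappa^iDg(a(R^{-i}y))$. The function $V$ is integrable because $\norm g_*<\infty$, so it is finite almost everywhere. Moreover $R^{j-1}y$ is the base point of $T^{n-1}x$, whose law does not depend on $n$. The oscillations therefore form a tight family. If $c_Q$ is any value of $G_n$ on $Q$, we obtain $S_nf\approx\sum_Qc_Q1_Q$.

Using Lemma~\ref{lem:eagleson} in the second step, we conclude that
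\begin{align*}
\Phi_{n+k}(s)&=\sum_Qm(Q)e^{isc_Q}\int h_Q(y)\,e^{isS_kf(y,0)}\dd\mu(y)+o(1)\\
&=\sum_Qm(Q)e^{isc_Q}\,\Phi_k(s)+o(1)=\Phi_n(s)\Phi_k(s)+o(1),
\end{align*}
uniformly in $n$ and $k$.
\end{proof}

\section{Limit theorems for towers}\label{sec:tower}

In this section we prove Theorem~\ref{thm:tower}. Note that $\int g\dd\mu=\bphi\int f\dd m=0$.

\subsection{The dichotomy}

Assume first that $g\in L^2(\mu)$. We use Gordin's decomposition on the base. By Lemma~\ref{lem:spectral} and \eqref{gap}, the series $u=\sum_{n\ge1}\boL^ng$ converges in $\boG$. The function $h_0=g+u-u\circ R$ lies in $L^2(\mu)$ and satisfies $\boL h_0=0$. On the tower, define
\[
h(y,\ell)=h_0(y)\,1_{\{\ell=\phi(y)-1\}},\qquad U(y,\ell)=u(y)+S_\ell f(y,0).
\]
A direct check gives $f=h+U\circ T-U$, and $h\in L^2(m)$. The transfer operator of $T$ sends $h$ to the function equal to $\boL h_0=0$ on the base and to $0$ elsewhere. So the $h\circ T^n$ are stationary ergodic reverse martingale differences. They satisfy the central limit theorem with variance $\int h^2\dd m$, and the coboundary is negligible in probability.

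The other half of (i) rests on the following proposition, in which Lemma~\ref{lem:avg} is applied to sums with values in the circle.

\begin{prop}\label{prop:L2}
If $\limsup_n|\Phi_n(t/\sqrt n)|>0$ for some $t\ne0$, then $g\in L^2(\mu)$.
\end{prop}

\begin{proof}
Write $s=t/\sqrt n$, and let $n\to\infty$ along a sequence on which $|\Phi_n(s)|\ge c>0$. Fix $\eta>0$ with $4\bphi\sqrt{12\eta}\le1/4$. Fix an integer $q$ with $c^{1/q}\ge1-\eta$, and put $L=\lfloor n/(2q)\rfloor$.

\emph{Step 1: short times.} Let $k<2L$. Write $n=k+\dots+k+(n-qk)$ and apply Lemma~\ref{lem:mult} $q$ times. This gives $c\le|\Phi_k(s)|^q+o(1)$, uniformly in $k$. So for large $n$,
\begin{equation}\label{modulus}
|\Phi_k(s)|^2\ge1-3\eta\qquad(0\le k<2L).
\end{equation}

\emph{Step 2: removing a drift.} The operator $Wu=e^{isf}u\circ T$ is an isometry of $L^2(m)$, and $\Phi_k(s)=\langle W^k1,1\rangle$. By Herglotz's theorem there is a probability measure $\nu_n$ on $(-\pi,\pi]$ with $\Phi_k(s)=\int e^{ik\theta}\dd\nu_n(\theta)$ for all $k\ge0$. Put
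\[
\Delta(\theta)=\frac1{2L}\sum_{k<2L}\int|e^{i(sS_kf-k\theta)}-1|^2\dd m
=\frac1{2L}\sum_{k<2L}\bigl(2-2\operatorname{Re}(\Phi_k(s)e^{-ik\theta})\bigr).
\]
By \eqref{modulus},
\[
\int\Delta\dd\nu_n=\frac1{2L}\sum_{k<2L}(2-2|\Phi_k(s)|^2)\le6\eta ,
\]
so that $\nu_n\{\Delta\le12\eta\}\ge1/2$.

Now fix $K>0$ and let $P=\lceil K\sqrt n\rceil$. Since $\norm{S_kf}_{L^1}=o(k)$, we have $\max_{k<P}|1-\Phi_k(s)|\to0$. Hence $\int P^{-1}\sum_{k<P}\cos(k\theta)\dd\nu_n\to1$. The integrand is at most $1$ everywhere, and at most $1/2$ when $|\theta|\ge2\pi/P$. It follows that $\nu_n\{|\theta|\ge2\pi/(K\sqrt n)\}\to0$ for every $K$. We can thus choose $\theta_n$ such that
\[
\Delta(\theta_n)\le12\eta\qquad\text{and}\qquad\gamma_n:=\theta_n/s\to0 .
\]

\emph{Step 3: passing to the base.} Apply Lemma~\ref{lem:avg} to
\[
\rho(x,k)=|e^{isS_k(f-\gamma_n)(x)}-1| .
\]
By the Cauchy--Schwarz inequality, $\int a_L\dd m\le2\sqrt{12\eta}$. The function induced by $f-\gamma_n$ is $g_n=g-\gamma_n\phi$. Let $N=\lfloor L/(2\bphi)\rfloor$, so that $\mu\{\phi_N>L\}\to0$. If $y$ has law $\mu$, the points $(y,0)$ and $T^{\phi_N(y)}(y,0)=(R^Ny,0)$ both have a law bounded by $\bphi\,m$. Taking $\tau=\phi_N(y)$ in Lemma~\ref{lem:avg}, we get, for large $n$,
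\[
\int|e^{isS_N^Yg_n}-1|\dd\mu\le4\bphi\sqrt{12\eta}+2\mu\{\phi_N>L\}\le\frac12 .
\]

\emph{Step 4: conclusion.} The norms $\norm{g_n}_*$ are bounded, because $\phi$ is integrable and $D\phi(a)=0$. By Step 3 and \eqref{powers}, $|\lambda(sg_n)|^N\ge1/4$ for large $n$. So $1-|\lambda(sg_n)|\le(\log4)/N\le Cs^2$, with $C$ independent of $n$. By \eqref{eigen},
\[
\iint\bigl[1-\cos\bigl(s(g_n(y)-g_n(y'))\bigr)\bigr]\dd\mu(y)\dd\mu(y')
=1-\left|\int e^{isg_n}\dd\mu\right|^2\le Cs^2 .
\]
Divide by $s^2$. Since $s\to0$ and $g_n\to g$ pointwise, Fatou's lemma shows that $\iint(g(y)-g(y'))^2\dd\mu\dd\mu<\infty$. Hence $g\in L^2(\mu)$.
\end{proof}

If $g\notin L^2(\mu)$, then $\Phi_n(t/\sqrt n)\to0$ for all $t\ne0$. By Esseen's concentration inequality and dominated convergence,
\[
\sup_Am\{|S_nf-A|\le K\sqrt n\}\le CK\int_{|t|\le1/K}|\Phi_n(t/\sqrt n)|\dd t\to0 .
\]
This completes the proof of (i).

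\subsection{Stability and regular variation}

Assume the hypotheses of (ii). By Lemma~\ref{lem:mult}, for each $k\ge1$ the sequence $(S_{kn}f-kA_n)/B_n$ converges in law to the sum of $k$ independent copies of $\boW$. On the other hand, $(S_{kn}f-A_{kn})/B_{kn}\lawto\boW$. By the convergence of types theorem \cite{Fe}, $\boW$ is stable of some index $p\in(0,2]$, and
\begin{equation}\label{types}
\frac{B_{kn}}{B_n}\to k^{1/p},\qquad\frac{A_{kn}-kA_n}{B_n}\ \text{ converges.}
\end{equation}
In particular $|\Phi_n(t/B_n)|\to e^{-c|t|^p}$ locally uniformly in $t$, for some $c>0$.

We claim that $B_{n'}\le(1+o(1))B_n$ as $n'\to\infty$, uniformly in $n\ge n'$. Otherwise there are sequences $n\ge n'\to\infty$ along which $B_n/B_{n'}\to b\in[0,1)$. For $s=1/B_{n'}$, Lemma~\ref{lem:mult} gives $|\Phi_n(s)|\le|\Phi_{n'}(s)|+o(1)$. In the limit this reads $e^{-cb^p}\le e^{-c}$, which is false.

Fix $r>0$ and an integer $k>1/r$. For large real $t$ and $n=\lfloor t/k\rfloor$, we have
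\[
kn\le\lfloor t\rfloor\le(k+1)n,\qquad
\lfloor rk\rfloor n\le\lfloor rt\rfloor\le\lceil r(k+1)\rceil n .
\]
By the claim and \eqref{types}, every limit point of $B_{\lfloor rt\rfloor}/B_{\lfloor t\rfloor}$ lies between $(\lfloor rk\rfloor/(k+1))^{1/p}$ and $(\lceil r(k+1)\rceil/k)^{1/p}$. Letting $k\to\infty$ proves regular variation of index $1/p$.

Since $S_nf/n\to0$ and $\boW$ is nondegenerate, we have $B_n=o(n)$, and then $A_n=o(n)$. So $p\ge1$, and
\[
\frac{A_n}{B_n}=\sum_{j\ge0}2^{-j-1}\,\frac{2A_{2^jn}-A_{2^{j+1}n}}{B_{2^jn}}\cdot\frac{B_{2^jn}}{B_n}.
\]
Each term converges as $n\to\infty$, by \eqref{types}. If $p>1$, pick $H\in(1/p,1)$. For large $n$ the $j$-th term is bounded by $C2^{-j(1-H)}$, again by \eqref{types}. Hence $A_n/B_n$ converges. This proves (ii).

\subsection{Comparison with independent sums}

Let $g\notin L^2(\mu)$. If either convergence in (iii) holds, then $B_n\sim B(n)$ for a normalization $B$, and $B_n/\sqrt n\to\infty$. For the Birkhoff sums this follows from (ii) and (i). For the independent sums it is classical \cite{Fe}.

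Put $b_k=B(k\bphi)$. By \eqref{powers} and \eqref{eigen}, for each $t\in\R$ and large $k$,
\[
\left|\int e^{itS_k^Yg/b_k}\dd\mu-\bigl(\E e^{itZ_1/b_k}\bigr)^k\right|
\le C\left(\frac{|t|}{b_k}+\varrho_1^k+\frac{kt^2}{b_k^2}\right)\to0 .
\]
So $S_k^Yg/b_k\lawto\boW$ if and only if $(Z_1+\dots+Z_k)/b_k\lawto\boW$. By Theorem~\ref{thm:susp}, the first of these is equivalent to $S_nf/B_n\lawto\boW$. The second is equivalent to the right side of (iii), because $b_{\lfloor n/\bphi\rfloor}\sim B_n$ and $\lfloor n/\bphi\rfloor$ takes all integer values $k\geq 0$. This proves (iii).

\subsection{Almost-sure limit theorems}

Under the hypotheses of (iv), $B_n\sim B(n)$ for a normalization $B$, either by assumption or by (ii). By Theorem~\ref{thm:susp}, $S_k^Yg/B(k\bphi)\lawto\boW$. We now use two results of Chazottes and Gou\"ezel.

The first, \cite[Theorem 2.11]{CG}, says that convergence in law along a renormalizing sequence implies the almost-sure limit theorem with the same limit, under four spectral conditions. For the compact inclusion $\boG\subset L^1(\mu)$ and the operators $\boL_{tg}$ with $t$ small, these are as follows.
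\begin{enumerate}
\item $\int e^{itS^Y_ng\circ R^k}e^{it'S^Y_kg}\dd\mu=\int\boL_{tg}^n\boL_{t'g}^k1\dd\mu$.
\item The operators $\boL_{tg}$ satisfy a uniform Lasota--Yorke inequality, and are uniformly bounded on $L^1(\mu)$.
\item The eigenvalues of $\boL$ of modulus at least $1$ are simple, and $\boL$ preserves the integral.
\item $\norm{\boL_{tg}-\boL}_{\boG\to L^1}\le C|t|^{\beta_0}$ for some $\beta_0>0$.
\end{enumerate}
The first holds by definition, the third by \eqref{gap}, and the fourth by Lemma~\ref{lem:spectral}. For the second, choose $N$ with $C\varrho^N\le1/4$ in \eqref{gap}. For small $t$, Lemma~\ref{lem:spectral} gives $\norm{\boL_{tg}^Nu}\le\frac12\norm u+\norm u_{L^1}$. This can be iterated, since $\boL_{tg}$ is a contraction of $L^1(\mu)$. So $S_k^Yg/B(k\bphi)$ satisfies an almost-sure limit theorem towards $\boW$.

The second result, \cite[Theorem 2.14]{CG}, says that for an integrable $f$ on an ergodic system, an almost-sure limit theorem for $S_k^Yf_Y/B(k/m(Y))$ implies one for $S_nf/B(n)$, with the same limit. We apply it to the base of the tower, which has measure $1/\bphi$. This proves (iv), and completes the proof of Theorem~\ref{thm:tower}.

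\section{Limit theorems for diffeomorphisms}\label{sec:smooth}

We prove Theorem~\ref{thm:smooth} by reducing it to Theorem~\ref{thm:tower}. The reduction follows the one used by Sarig in \cite{Sa1}, and relies on two known results.

\medskip\noindent
\textbf{Coding} (Sarig \cite{Sa2} for surfaces, Ben Ovadia \cite{BO} in all dimensions). Fix $\chi>0$. There are a two-sided countable Markov shift $(\Sigma,\mathsf S)$ and a H\"older continuous map $\pi:\Sigma\to M$ with $\pi\circ\mathsf S=T\circ\pi$, such that the following holds.
\begin{enumerate}
\item[(a)] Every ergodic probability measure on $\Sigma$ projects to a measure with the same entropy. Every ergodic measure on $M$ which has exponents of both signs, and none in $[-\chi,\chi]$, is the projection of an ergodic probability measure on $\Sigma$.
\item[(b)] There is an invariant splitting $T_{\pi x}M=E^s(x)\oplus E^u(x)$, H\"older continuous in $x\in\Sigma$, such that $E^s$ is exponentially contracted in the future and $E^u$ in the past.
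\end{enumerate}

\noindent
\textbf{Equilibrium measures} (Buzzi and Sarig \cite{BS}). On a transitive one-sided countable Markov shift, let $\psi$ be a bounded H\"older potential of finite pressure $P$. Any equilibrium measure of $\psi$ is equivalent to a measure $\nu$ which is finite and positive on cylinders, and which is conformal: each inverse branch $v$ of the shift has Jacobian $e^{\psi\circ v-P}$ with respect to $\nu$.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
\emph{Step 1: lifting the measure.} A nonatomic ergodic hyperbolic measure has exponents of both signs. So for small $\chi$ it has an ergodic lift $\hat m$, which is carried by an irreducible component $\Sigma'$ of $\Sigma$. We claim that $\hat m$ is an equilibrium measure on $\Sigma'$ for a bounded H\"older potential $\psi$ of finite pressure.

If $m$ is an equilibrium measure for a H\"older function $\psi_0$ on $M$, take $\psi=\psi_0\circ\pi$ and use (a). If $m$ satisfies Pesin's formula, take $\psi(x)=-\log|\det DT|_{E^u(x)}|$, which is bounded and H\"older by (b). For an ergodic measure on $\Sigma'$, the integral of $-\psi$ is the sum of the positive exponents of its projection. By (a) and Ruelle's inequality, its entropy plus the integral of $\psi$ is at most $0$. Equality holds for $\hat m$, which proves the claim.

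\emph{Step 2: one-sided functions.} By Sinai's lemma (see \cite{Sa1} for countable alphabets), $\psi$ and $f\circ\pi$ are cohomologous, through bounded functions, to bounded H\"older functions $\psi^+$ and $f^+$ which depend only on the nonnegative coordinates. The image $m^+$ of $\hat m$ on the one-sided shift $\Sigma^+$ is an equilibrium measure for $\psi^+$. Let $\nu$ be the corresponding conformal measure. Fix $\kappa<1$ such that $\psi^+$ and $f^+$ vary by at most $C\kappa^n$ on cylinders of length $n$.

\emph{Step 3: the induced map.} Fix a symbol $b$, and let $Y$ be the set of sequences which start with $b$ and contain $b$ infinitely often. It has positive measure. Let $\phi$ be the first return time to $Y$, $R$ the induced map, and $\mu=m^+(\,\cdot\,|Y)$. Let $\alpha$ be the partition of $Y$ according to the first loop from $b$ to $b$. Then $\phi$ is constant on each $a\in\alpha$, it is integrable by Kac's formula, and $R$ maps $a$ bijectively onto $Y$. Give $Y$ the distance $\kappa^j$, where $j$ is the number of initial loops that two points have in common. The inverse branches $v_a$ contract this distance by the factor $\kappa$.

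If $y,y'\in Y$ have $j$ initial loops in common, then $v_ay$ and $v_ay'$ agree on at least their first $\phi(a)+j$ coordinates. The function $g$ induced by $f^+$ therefore satisfies
\[
|g(v_ay)-g(v_ay')|\le C\sum_{k<\phi(a)}\kappa^{\phi(a)+j-k}\le C'\kappa^j .
\]
So $\sup_aDg(a)<\infty$. Since $|g|\le\norm{f^+}_\infty\phi$, we get $\norm g_*<\infty$.

The same estimate for $\psi^+$ shows that the logarithms of the Jacobians of the $v_a$ with respect to $\nu$ are uniformly Lipschitz. A map with full branches and this distortion bound has a unique absolutely continuous invariant probability measure, and the logarithm of its density is Lipschitz \cite{AD,Yo2}. This measure must be $\mu$. Hence $R$ is Gibbs--Markov for $\mu$.

\emph{Step 4: conclusion.} The system $(\Sigma^+,m^+)$ is a factor of the tower over $R$ with roof $\phi$, and the lift of $f^+$ satisfies the hypotheses of Theorem~\ref{thm:tower}. The sequence $(S_nf)_n$ under $m$ has the same law as $(S_n(f\circ\pi))_n$ under $\hat m$, and the latter differs from $(S_nf^+)_n$ by a uniformly bounded amount. Limit theorems with $B_n\to\infty$, almost-sure limit theorems and escape depend only on the law of the sequence of sums, and are insensitive to bounded errors. So (i)--(iv) follow from Theorem~\ref{thm:tower}, with $c=1/\bphi$, except for the statement on coboundaries.

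If $f$ is a measurable coboundary, then $S_nf/\sqrt n\to0$ in probability. Conversely, if $\sigma=0$, then $h=0$ in Theorem~\ref{thm:tower}(i). The sequence $S_nf$ is then tight, and $f$ is a measurable coboundary by Schmidt's criterion \cite{Sc}.
\end{proof}

\section{A central limit theorem with no almost-sure version}\label{sec:counter}

We prove Theorem~\ref{thm:counter}. The idea is to add to a chaotic observable a function over a Liouville rotation. Its sums will be large at any given time only on a small set, but for almost every point they will be large during infinitely many long ranges of scales.

Let $q_1=2$, $q_{j+1}=2^{q_j}$ and $\omega=\sum_j1/q_j$, an irrational number. Modulo $1$, $q_j\omega$ is equal to $\delta_j=\sum_{i>j}q_j/q_i$, and $q_j2^{-q_j}\le\delta_j\le2q_j2^{-q_j}$. For $j\ge4$, choose a smooth function $\psi_j:\T\to[0,1]$ which equals $1$ on an arc $\Gamma_j$ of length $1/j$, vanishes outside an arc $\Gamma_j'$ of length $2/j$, and satisfies $\norm{\psi_j}_{C^r}\le C_rj^r$ for all $r$. Put
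\[
f_j(x)=\delta_j^{-3/4}\bigl(\psi_j(q_jx+\delta_j)-\psi_j(q_jx)\bigr),\qquad f_0=\sum_{j\ge4}f_j .
\]
Since $\norm{f_j}_{C^r}\le C_r\delta_j^{1/4}j^{r+1}q_j^r$, the function $f_0$ is $C^\infty$, and it has zero mean. For the rotation by $\omega$,
\begin{equation}\label{telescope}
S_nf_j(x)=\delta_j^{-3/4}\bigl(\psi_j(q_jx+n\delta_j)-\psi_j(q_jx)\bigr).
\end{equation}

Let $T(z,x)=(Az,x+\omega)$ on $\T^2\times\T$, where $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. This map is ergodic, as the product of a mixing map and an ergodic one. Let $f(z,x)=h(z)+f_0(x)$, with $h(z)=\sqrt2\cos(2\pi z_1)$. The functions $h\circ A^n$ are orthonormal. So the central limit theorem for Anosov maps gives $S_nh/\sqrt n\lawto\boN(0,1)$, and the Rademacher--Menshov theorem gives $S_nh=o(n^{0.55})$ almost everywhere.

\medskip\noindent
\emph{The central limit theorem holds.} The intervals $I_j=[\delta_j^{-1/4},\delta_j^{-2}]$, $j\ge4$, are disjoint. The indices $j$ with $n>\delta_j^{-2}$ contribute at most $2n^{3/8}$ in total to $|S_nf_0|$, by \eqref{telescope}. If $n<\delta_j^{-1/4}$, then
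\[
|S_nf_j|\le Cjn\delta_j^{1/4}\le Cj\delta_j^{1/16}n^{1/4},
\]
and $\sum_jj\delta_j^{1/16}<\infty$. Therefore, uniformly in $x$,
\begin{equation}\label{oneterm}
S_nf_0=S_nf_j+O(n^{3/8})\quad\text{if }n\in I_j,
\end{equation}
and $S_nf_0=O(n^{3/8})$ if $n$ lies in no $I_j$. By \eqref{telescope}, $S_nf_j$ vanishes outside a set of measure $4/j$. Hence $S_nf_0/\sqrt n\to0$ in probability, and $S_nf/\sqrt n\lawto\boN(0,1)$.

\medskip\noindent
\emph{The almost-sure version fails.} The set $E_j=\{x:q_jx\in\Gamma_j\}$ has measure $1/j$. It is $1/q_j$-periodic and consists of $q_j$ arcs. So for $i<j$ the measure of $E_i\cap E_j$ is $1/(ij)+O(q_i/q_j)$, and $\sum_{i<j}q_i/q_j<\infty$. By the second moment form of the Borel--Cantelli lemma, almost every $x$ belongs to infinitely many $E_j$.

Let $x\in E_j$, put $N_j=\lfloor\delta_j^{-5/4}\rfloor$, and consider the integers $n\in[\delta_j^{-1},N_j]\subset I_j$. The sum of $1/n$ over them is $(1/5+o(1))\log N_j$. Call $n$ exceptional if $q_jx+n\delta_j\in\Gamma_j'$. Among any $\lceil\delta_j^{-1}\rceil$ consecutive integers, the exceptional ones form a proportion $O(1/j)$. So they contribute $o(\log N_j)$ to this sum. For the other $n$, \eqref{telescope} gives
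\[
S_nf_j(x)=-\delta_j^{-3/4}\le-n^{3/5}.
\]
By \eqref{oneterm} and the bound on $S_nh$, for almost every $z$ and all large $j$, these $n$ satisfy
\[
\frac{S_nf(z,x)}{\sqrt n}\le-\frac12n^{1/10}\le-\frac12\delta_j^{-1/10}.
\]
Thus, for almost every $(z,x)$ and infinitely many $j$, the logarithmic average up to time $N_j$ gives mass at least $1/5-o(1)$ to the half-line $(-\infty,-\delta_j^{-1/10}/2]$. These measures are not tight, and Theorem~\ref{thm:counter} is proved.

\begin{rmq}
In this example the maxima are not tight either. During $n=\lceil\delta_j^{-1}\rceil$ steps, the function $\psi_j(q_jx+k\delta_j)$ takes both values $0$ and $1$. By \eqref{telescope} and the bounds leading to \eqref{oneterm}, $\max_{k\le n}|S_kf|\ge n^{3/4}/3$ for almost every point and large $j$. So \cite[Theorem 2.12]{CG} does not apply to suspensions over this system, whereas Theorem~\ref{thm:susp} gives the central limit theorem for every integrable roof and every observable with induced function $f$.
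\end{rmq}

\end{document}
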